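\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Pic}{\mathrm{Pic}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\newcommand{\wh}{\widehat}
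\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Horizontal non-vanishing of Heegner points\\ with one small auxiliary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\GL_2$ of parallel weight two over a totally real field $F$. Burungale and Tian conjectured that, over a CM quadratic extension $K/F$, at least $|D_K|^{1/2-\varepsilon}$ self-dual twists of $\pi$ with a fixed conductor vanish at the centre to the least order allowed by the root number. For root number $-1$, we prove this bound for every $K$ of large discriminant, provided that the conductor may contain one further prime, of norm $O(|D_K|^{\varepsilon})$. In particular, every imaginary quadratic field over which a given rational elliptic curve has root number $-1$ has a ring class field of conductor $O(|D_K|^{\varepsilon})$ over which the rank is $\gg |D_K|^{1/2-\varepsilon}$, once $|D_K|$ is large. For root number $+1$, we prove the bound with no auxiliary prime for the smallest non-trivial infinity types.

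The proof uses neither subconvexity nor equidistribution. It combines Kummer theory, the height of CM points, and a congruence between Heegner points of prime conductor and toric periods of a differential form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\BQ$ and $K$ an imaginary quadratic field over which $E$ has root number $-1$. The Heegner points attached to $K$ form a Galois orbit of size about $|D_K|^{1/2}$, and one expects few linear relations among them. By the Gross--Zagier formula, this means that most twists of $L(s,E_K)$ by class group characters have a simple zero at the centre. The problem is called horizontal when $K$ varies. Its difficulty is that the family is small: it has about $|D_K|^{1/2}$ members, each of conductor about $|D_K|^2$. In this article we obtain the expected exponent $1/2$ for each individual $K$, after enlarging the family by a factor $|D_K|^{\varepsilon}$.

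The setting is as follows. Let $F$ be a totally real field with ring of ad\`eles $\BA$. Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\BA)$ of parallel weight two, with conductor $\fn$ and finite order central character $\omega$. Let $\fc$ be a non-zero ideal of $\CO_F$. For a CM quadratic extension $K/F$, we consider the Hecke characters $\chi$ over $K$ such that
\begin{itemize}
\item[(C1)] $\omega\cdot\chi|_{\BA^\times}=1$, and
\item[(C2)] the conductor of $\chi$ is $\fc\CO_K$.
\end{itemize}
The Rankin--Selberg L-function $L(s,\pi,\chi)$ is then self-dual, with root number $\epsilon(\pi,\chi)=\pm1$. The following is the weight two case of \cite[Conj.~1.1]{BT}.

\begin{conj}[Burungale--Tian]\label{conj}
Fix $\pi$, $\fc$, an infinity type and $i\in\{0,1\}$. Let $K$ vary over the CM quadratic extensions of $F$ which admit a character of this infinity type satisfying (C1) and (C2) and having root number $(-1)^i$. Then $L^{(i)}(1/2,\pi,\chi)\neq0$ for $\gg_\varepsilon|D_K|^{1/2-\varepsilon}$ characters $\chi$ of this infinity type satisfying (C1) and (C2).
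\end{conj}

Let $\fX_{K,\fc}$ be the set of finite order characters satisfying (C1) and (C2). Let $\Theta_\fc$ be the set of $K$ for which some member of $\fX_{K,\fc}$ has root number $-1$. We write $h_K$ for the relative class number, $r_K$ for the number of primes of $F$ ramified in $K$, and $\eta_K$ for the quadratic character of $K/F$. We put
$$\lambda_K=\log|D_K|+\Big|\frac{L'}{L}(1,\eta_K)\Big|.$$
Implied constants may depend on $\pi$ and $\fc$, but never on $K$ or on the prime $\fp$ below. The main theorem of the article concerns root number $-1$.

\begin{thm}\label{main1}
For all but finitely many $K\in\Theta_\fc$, there is a finite set $\CE_K$ of primes of $F$ with the following properties.

(1). For every prime $\fp\notin\CE_K$,
$$\#\Big\{\chi\in\fX_{K,\fc\fp}\ \Big|\ \ord_{s=1/2}L(s,\pi,\chi)=1\Big\}
\ \gg\ 4^{-r_K}\,h_K\,\varphi\big(\Nm\fp-\eta_K(\fp)\big)
\ \gg_\varepsilon\ \big(|D_K|^{1/2}\,\Nm\fp\big)^{1-\varepsilon}.$$

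(2). We have
$$\sum_{\fp\in\CE_K}\log\Nm\fp\ \ll_\varepsilon\ |D_K|^{\varepsilon}.$$
If no prime dividing $\fn$ ramifies in $K$, then this sum is $O(\lambda_K)$.

In particular, each such $K$ has a prime $\fp$ with $\Nm\fp\ll_\varepsilon|D_K|^\varepsilon$ for which $L'(1/2,\pi,\chi)\neq0$ for $\gg_\varepsilon|D_K|^{1/2-\varepsilon}$ characters $\chi\in\fX_{K,\fc\fp}$.
\end{thm}

\begin{remark}
(1). Since $|\fX_{K,\fc\fp}|\ll h_K\Nm\fp$, the exponents of $|D_K|$ and $\Nm\fp$ are both optimal.

(2). If the real zeros $\beta$ of $L(s,\eta_K)$ satisfy $(1-\beta)\log|D_K|\gg_F1$, then $\lambda_K\ll\log|D_K|$. This exclusion of Landau--Siegel zeros is the subject of the recent preprints \cite{OAI} for $F=\BQ$ and \cite{Ba} in general. Granting it, the auxiliary prime can be taken of norm $O(\log|D_K|)$ when no prime dividing $\fn$ ramifies in $K$. None of our proofs depends on these preprints.

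(3). Theorem \ref{main1} does not prove Conjecture \ref{conj} for $i=1$. The set $\CE_K$ depends on $K$, and we cannot show that a prime chosen in advance avoids it for all large $K$.
\end{remark}

For elliptic curves the result takes the following form. Let $K[c]$ denote the ring class field of conductor $c$ of an imaginary quadratic field $K$.

\begin{cor}\label{elliptic}
Let $E$ be an elliptic curve over $\BQ$.

(1). Let $K$ be any imaginary quadratic field of sufficiently large discriminant such that $L(s,E_K)$ has root number $-1$. Then there is a prime $p\ll_\varepsilon|D_K|^\varepsilon$ with
$$\rank_\BZ E(K[p])\gg_\varepsilon|D_K|^{1/2-\varepsilon}.$$

(2). Let $0<\delta<1$. Suppose that the primes of bad reduction of $E$ split in $K$, and that $|D_K|$ is a prime which is large in terms of $E$ and $\delta$. Then the following holds for all primes $p$ outside a set with $\sum\log p\ll_E\lambda_K/\delta$. Among the characters $\chi$ of $\Gal(K[p]/K)$ which are faithful on $\Gal(K[p]/K[1])$, a proportion at least $1-\delta$ give $L(s,E,\chi)$ a simple zero at the centre, and
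$$\rank_\BZ E(K[p])\ \ge\ (1-\delta)\,h_K\,\varphi\big(p-\eta_K(p)\big).$$
\end{cor}

Our result for root number $+1$ needs no auxiliary prime. For a real place $\tau$ of $F$, let $\fX_{K,\tau,\fc}$ be the set of characters satisfying (C1) and (C2) whose component at $\tau$ is $z\mapsto z/\ov z$, for a chosen identification $K_\tau\simeq\BC$, and whose other infinite components are trivial.

\begin{thm}\label{main0}
For all but finitely many $K$ such that some member of $\fX_{K,\tau,\fc}$ has root number $+1$,
$$\#\Big\{\chi\in\fX_{K,\tau,\fc}\ \Big|\ L(1/2,\pi,\chi)\ne0\Big\}\ \gg\ 4^{-r_K}h_K\ \gg_\varepsilon\ |D_K|^{1/2-\varepsilon}.$$
\end{thm}

Thus Conjecture \ref{conj} holds for these infinity types. The method does not apply to finite order characters with root number $+1$.

Horizontal non-vanishing over $\BQ$ was studied by Michel and Venkatesh \cite{MV}. They obtained $|D_K|^\delta$ non-vanishing central values for a small $\delta>0$, and a similar bound for Heegner points under a hypothesis on small split primes. Templier \cite{Te} proved unconditionally that the Heegner points of discriminant $D_K$ generate a group of rank at least $|D_K|^\delta$. Hansen \cite{Ha} treats certain totally real fields of class number one. For arbitrary $F$, Burungale--Hida \cite{BH} and Burungale--Tian \cite{BT} deduced from the Andr\'e--Oort conjecture that the number of non-vanishing twists tends to infinity. These results keep the conductor fixed, so Theorem \ref{main1} does not contain them. However, an auxiliary prime of norm $|D_K|^\varepsilon$ makes no difference to the usual analytic obstacle. To reach the exponent $1/2$ by comparing first and second moments, one would need a second moment bound strong enough to give $L^{(i)}(1/2,\pi,\chi)\ll|D_K|^{1/4+\varepsilon}$ for each $\chi$. This is well beyond the Weyl exponent $1/3$.

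The proof has three steps. Let $\Phi:X_U\to A$ be a parametrisation of an abelian variety attached to $\pi$ by a Shimura curve. Let $f$ be the pull-back of an invariant differential, and $P$ a point with CM by $K$.

First, we consider the values of $f$ on the orbit of $P$. The group $K^\times$ acts on the cotangent line at $P$ through $\alpha\mapsto(\alpha/\ov\alpha)^{\pm1}$, so the Fourier coefficients of these values are toric periods against characters of \emph{infinite} order. The values of such a character generate a Kummer extension of degree nearly $h_K$. Hence a single non-zero period has nearly $h_K$ non-zero conjugates. One non-zero period exists because $f$ has finitely many zeros. This proves Theorem \ref{main0}. The use of such conjugates goes back to Rohrlich \cite{Ro}, and is standard in the study of canonical Hecke characters; see for instance \cite{MY,Ma}.

Second, the first step provides a non-zero determinant of size nearly $h_K$ whose entries are values of $f$. By the product formula, this matrix can lose a fixed proportion of its rank modulo only a few primes. Their number is controlled by the height of $P$, which is $O(|D_K|^\varepsilon)$ by the averaged Colmez formula \cite{AGHP,YZ}. The same formula enters \cite{BT} through the Andr\'e--Oort conjecture.

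Third, two CM points of conductor $\fp$ which are conjugate under inertia coincide modulo a prime above $\fp$, so their secant is a tangent vector to the special fibre. The difference of the corresponding Heegner points lies in the formal group of $A$, and its leading term is a value of $f$ modulo $\fp$. The rank of the Heegner points is therefore at least the rank of our matrix modulo $\fp$, up to a bounded loss. This congruence may be regarded as a tame, first order analogue of the $p$-adic Waldspurger formulae of Bertolini--Darmon--Prasanna \cite{BDP} and Liu--Zhang--Zhang \cite{LZZ}. We prove it directly, for split and inert primes alike. This is why no hypothesis on small split primes is needed.

In \S2 we collect the required facts on Shimura curves. The first two steps are carried out in \S3 and the third in \S4. In \S5 we choose test vectors and deduce the statements above.

\section*{Notation}

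We fix $\ov\BQ\subset\BC$, regard $F$ as a subfield of $\ov\BQ$ through a real place $\tau$, and put $n=[F:\BQ]$. For a number field $L$, let $\wh L$ be its ring of finite ad\`eles. If $L\supset F$, then $\wh L^{(\fp),\times}$ is the group of finite id\`eles with component $1$ above $\fp$. We write $\Pic_{K/F}$ for the quotient of $\Cl_K$ by the image of $\Cl_F$, so that $h_K=|\Pic_{K/F}|$. Euler's function is denoted by $\varphi$.

For a place $w$ of $L$ or of $\ov\BQ$, the absolute value $|\cdot|_w$ extends the usual one on $\BQ$. With $d_w=[L_w:\BQ_w]/[L:\BQ]$, the product formula reads $\sum_wd_w\log|x|_w=0$ for $x\in L^\times$. If $L\supset F$ and $\varpi\in F$ is a uniformiser at $\fp$, then
\begin{equation}\label{unif}
-\sum_{w|\fp}d_w\log|\varpi|_w=\frac1n\log\Nm\fp.
\end{equation}

\section{CM points on Shimura curves}

This section states the known results that we use. We follow the conventions of \cite[\S\S1.2--1.3, \S3.1]{YZZ}.

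\subsection{Setup}
Let $\BB$ be a totally definite incoherent quaternion algebra over $\BA$, with finite part $\BB_f$. Let $X=\varprojlim X_V$ be the associated tower of Shimura curves, indexed by the open compact subgroups $V\subset\BB_f^\times$. Each $X_V$ is a connected smooth projective curve over $F$. An element $g\in\BB_f^\times$ acts by an $F$-automorphism $T_g:x\mapsto xg$ of $X$. If $B$ is the quaternion algebra over $F$ which is split at $\tau$ and agrees with $\BB$ elsewhere, then
$$X_V(\BC)=B^\times\backslash(\BC-\BR)\times\BB_f^\times/V\ \cup\ \{\text{cusps}\}.$$
Cusps occur only when $B=M_2(\BQ)$.

Between sufficiently small levels, the transition maps are \'etale away from the cusps. So a non-cuspidal point $x\in X(\ov\BQ)$ has a well defined cotangent line $\CL_x$, and a differential $f$ on any $X_V$ has a value $f(x)\in\CL_x$.

We fix a maximal order $R\subset\BB_f$ and a finite set $S$ of primes containing those above $2$ and those ramified in $\BB$. We also fix a level $U=\prod U_v\subset R^\times$ with $U_v=R_v^\times$ for $v\notin S$.

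\begin{defn}
A marked CM extension is a CM quadratic extension $K/F$ with $\CO_K^\times=\CO_F^\times$, together with an $\wh F$-embedding $\wh K\hookrightarrow\BB_f$ which sends $\wh\CO_K$ into $R$.
\end{defn}

The condition on units excludes only finitely many $K$. For a marked $K$, the group $U_K=U\cap\wh K^\times$ has index at most $[R^\times:U]$ in $\wh\CO_K^\times$. The marking is conjugate under $\BB_f^\times$ to an embedding $K\hookrightarrow B$, and a fixed point of $K^\times$ on $\BC-\BR$ gives a CM point $P\in X(\ov\BQ)$. For a suitable inclusion $K\subset\ov\BQ$ and normalisation $t\mapsto\sigma_t$ of the reciprocity map, it has the following properties.
\begin{itemize}
\item[(CM1)] For $\alpha\in K^\times$ we have $P\alpha=P$, and $T_\alpha^*$ acts on $\CL_P$ by $\xi(\alpha)$. Here $\xi$ is one of the two characters $\alpha\mapsto(\alpha/\ov\alpha)^{\pm1}$.
\item[(CM2)] We have $P\in X(K^\ab)$ and $P^{\sigma_t}=Pt$ for $t\in\wh K^\times$. For any $g$ and $V$, the image of $Pg$ in $X_V$ generates the class field of $K$ with group $\wh K^\times/K^\times(\wh K^\times\cap gVg^{-1})$.
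\end{itemize}
We put $G=\wh K^\times/K^\times U_K$ and let $H$ be the corresponding class field. The group $G$ surjects onto $\Pic_{K/F}$ with bounded kernel. By the Brauer--Siegel theorem,
\begin{equation}\label{BS}
|G|\asymp h_K=|D_K|^{1/2+o(1)}.
\end{equation}

\subsection{Integral models}
For a prime $v$, call a level \emph{$v$-good} if it has the form $R_v^\times V^{(v)}$ with $V^{(v)}$ sufficiently small. The first two facts below are due to Carayol \cite{Ca}, and to Deligne--Rapoport \cite{DR} for modular curves. Let $\fp\notin S$.
\begin{itemize}
\item[(M1)] The curves of $\fp$-good level have smooth proper models over $\CO_{F,\fp}$. The transition maps, and the maps $T_g$ with $g_\fp=1$, extend to finite morphisms of these models which are \'etale away from the cusps. CM points do not reduce to cusps.
\item[(M2)] Let $w|\fp$ be a place of $\ov\BQ$, and let $g\in R_\fp^\times\,\mathrm{diag}(\varpi,1)\,R_\fp^\times$. There exist $u\in\wh F^{(\fp),\times}$ and an element $\sigma$ of the decomposition group of $w$ over $F$ such that $Pg$ and $P^\sigma u$ have the same reduction modulo $w$ at every $\fp$-good level.
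\end{itemize}
Fact (M2) is the set-theoretic content of the Eichler--Shimura congruence relation \cite[\S10]{Ca}. By that relation, at each level the reduction of $Pg$ is obtained from that of $P$ by applying Frobenius or its inverse, followed in each case by a prescribed power of the central element $\varpi_\fp$. Either alternative passes to coarser levels, so one of them holds at all levels. The central element can be moved away from $\fp$ because $F^\times$ acts trivially.

We also use the metrised Hodge bundle of Yuan--Zhang \cite[\S4.2, Thm.~4.7]{YZ}. For each place $w$ of $\ov\BQ$ it gives a norm $\|\cdot\|_w$ on the lines $\CL_x$, compatibly with the Galois action. At an infinite place this is the hyperbolic norm $\|dz\|=2|\mathrm{Im}\,z|$. Above a prime $v$ it is defined by the relative dualising sheaf of the semistable models of $v$-good level, with logarithmic poles at the cusps. The Hecke correspondences away from $v$ preserve this sheaf, and for $v\notin S$ the models are those of (M1). Thus we have the following.
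\begin{itemize}
\item[(M3)] The map $T_g^*:\CL_{xg}\to\CL_x$ is an isometry for $\|\cdot\|_w$ if $w$ is infinite, or if $w|v$ and $g_v\in R_v^\times$. For a holomorphic differential $f$ on $X_U$ and a place $v$ of $F$, the norms $\|f(x)\|_w$ with $w|v$ are bounded independently of $x$.
\end{itemize}

\subsection{Heights}
Let $e$ be a basis of $\CL_P$. The height of $P$ is
$$h(P)=-\sum_wd_w\log\|e\|_w,$$
the sum being over the places of a number field over which $e$ is defined. It is independent of $e$.

\begin{prop}\label{height}
For marked $K$, we have $h(P)\ll_\varepsilon|D_K|^\varepsilon$. If no prime is ramified in both $K$ and $\BB$, then $h(P)\ll\lambda_K$.
\end{prop}

\begin{proof}
Suppose that there is no common ramification. Then \cite[Thm.~1.7]{YZ}, or the Chowla--Selberg formula in the case of modular curves, gives
$$n\,h(P)=-\frac{L'}{L}(0,\eta_K)-\frac12\log|D_K|+O(1)=\frac{L'}{L}(1,\eta_K)+\frac12\log|D_K|+O(1).$$
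Here $L$ is the finite part of the L-function, and the second equality is its functional equation. Siegel's theorem gives $\lambda_K\ll_\varepsilon|D_K|^\varepsilon$.

In the remaining case there are no cusps, and $h$ is a Weil height on $X_U$. We use the general bound for heights of special points. On a fixed Shimura variety, let a special point have Mumford--Tate torus $T$ with splitting field $E$, and let $i$ be the index of its level subgroup in the maximal compact subgroup of $T(\wh\BQ)$. Then its Weil height is $O_\varepsilon((i|D_E|)^\varepsilon)$. For abelian type this follows from the averaged Colmez formula (\cite[Cor.~3.3]{Ts}, \cite{BSY}); see also \cite[\S9]{PST}. For our point, $T$ is a subtorus of $\mathrm{Res}_{K/\BQ}\mathbb G_m$. So $E$ lies in the Galois closure of $K$, whence $|D_E|\le|D_K|^{O(1)}$, and $i\le[R^\times:U]$.
\end{proof}

\section{Non-vanishing of toric periods}

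We study the toric periods of a differential, first in characteristic zero and then modulo primes.

\subsection{Setup}
Fix a number field $L\supset F$ and a non-zero holomorphic differential $f$ on $X_U\otimes_FL$. For a marked $K$ and $t\in\wh K^\times$, put
$$b(t)=(T_t^*f)(P)\in\CL_P.$$
It follows from (CM1) that
\begin{equation}\label{equiv}
b(\alpha tu)=\xi(\alpha)\,b(t)\qquad(\alpha\in K^\times,\ u\in U_K).
\end{equation}

\begin{lem}\label{first}
If $|D_K|$ is large, then $b(t_0)\ne0$ for some $t_0$. For any such $t_0$, the function $a(t)=b(t)/b(t_0)$ takes values in $LH$.
\end{lem}

\begin{proof}
If $|D_K|$ is large, then $K$ does not embed in the field of constants of $X_U$, so $X_U\otimes_FK$ is connected. The images of the points $Pt$ in $X_U$ form a Galois orbit over $K$ of size $|G|$. They are therefore shared equally among the geometric components. On some component $f$ is non-zero, and its pull-back to $X$ vanishes above only finitely many points of that component. The first assertion now follows from \eqref{BS}.

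The number $a(t)$ is the value at $P$ of the ratio of $T_t^*f$ and $T_{t_0}^*f$. These are $L$-rational differentials of level $V=tUt^{-1}\cap t_0Ut_0^{-1}$. As $V\cap\wh K^\times=U_K$, the image of $P$ in $X_V$ is $H$-rational by (CM2).
\end{proof}

From now on $|D_K|$ is large, and we fix $t_0$ and the basis $e=b(t_0)$ of $\CL_P$. The character $\xi$ is trivial on $K^\times\cap U_K\subset\CO_F^\times$. So it has exactly $|G|$ extensions to a character $\Xi:\wh K^\times/U_K\to\ov\BQ^\times$. By \eqref{equiv} and Fourier inversion,
$$a=\sum_\Xi c(\Xi)\,\Xi,\qquad c(\Xi)=\frac1{|G|}\sum_{t\in G}a(t)\,\Xi(t)^{-1}.$$

\begin{defn}
Let $\rho$ be the number of $\Xi$ for which the toric period $c(\Xi)$ is non-zero.
\end{defn}

By the linear independence of characters, $\rho$ is also the rank of the matrix $(a(st))_{s,t\in\wh K^\times}$.

\subsection{Galois conjugation}
The next lemma is a form of Schinzel's theorem on abelian binomials \cite{Sc}. We include the short proof.

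\begin{lem}\label{radical}
Let $K$ be a number field whose only roots of unity are $\pm1$. If $x\in K^\ab$ and $x^m\in K^\times$ for some $m\ge1$, then $x^2$ is the product of an element of $K^\times$ and a root of unity.
\end{lem}

\begin{proof}
Consider the cocycle $\kappa(\sigma)=\sigma(x)/x$ of $\Gal(K^\ab/K)$ with values in $\mu_m$. Let $j_\sigma$ be an integer by which $\sigma$ acts on $\mu_m$. The identity $\kappa(\sigma\sigma')=\kappa(\sigma'\sigma)$ gives
$$\kappa(\sigma')^{j_\sigma-1}=\sigma'(\kappa(\sigma))/\kappa(\sigma).$$
So the order $j$ of the cohomology class of $\kappa$ divides $m$ and every $j_\sigma-1$. Hence $\mu_j\subset K$, and $j$ divides $2$. Thus $\kappa^2$ is the coboundary of some $\zeta\in\mu_m$, which means that $x^2/\zeta\in K$.
\end{proof}

\begin{prop}\label{kummer}
We have
$$\rho\ \ge\ \frac{h_K}{[L:F]\cdot|\Pic_{K/F}[4]|}\ \gg\ 4^{-r_K}h_K\ \gg_\varepsilon\ |D_K|^{1/2-\varepsilon}.$$
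\end{prop}

\begin{proof}
Choose $\Xi$ with $c(\Xi)\ne0$. For $\gamma\in\Gal(\ov\BQ/LK^\ab)$, the character $\gamma\circ\Xi$ also extends $\xi$. By Lemma \ref{first} we have $c(\gamma\circ\Xi)=\gamma(c(\Xi))\neq0$. Writing $K^\ab(\Xi)$ for the field generated by the values of $\Xi$, we obtain
$$\rho\ \ge\ [LK^\ab(\Xi):LK^\ab]\ \ge\ [K^\ab(\Xi):K^\ab]\big/[L:F].$$
Now $\Xi(t)^{|G|}\in K^\times$ for all $t$, and $K^\ab$ contains all roots of unity. Kummer theory therefore gives
$$[K^\ab(\Xi):K^\ab]=[G:G_0],\qquad G_0=\{t\in G\ |\ \Xi(t)\in K^\ab\}.$$

Let $t$ represent an element of $G_0$, and let $\fa$ be the fractional ideal of $t$. Raising to the power $|G|$ shows that $\Xi(t)$ generates the extension of $(\fa/\ov\fa)^{\pm1}$ to the ring of all algebraic integers. By Lemma \ref{radical}, the ideal $(\fa/\ov\fa)^2$ is then principal in $K$. Complex conjugation acts on $\Pic_{K/F}$ by inversion, so $\fa^4$ is trivial in $\Pic_{K/F}$. Thus $G_0$ maps into $\Pic_{K/F}[4]$, and the first inequality follows.

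The group $\Pic_{K/F}[2]$ consists of the classes fixed by conjugation. Its order is at most $|\Cl_F|\cdot|\Cl_K^{\Gal(K/F)}|$, which is $O(2^{r_K})$ by the ambiguous class number formula. Hence $|\Pic_{K/F}[4]|\le|\Pic_{K/F}[2]|^2\ll4^{r_K}$. Finally $4^{r_K}\ll_\varepsilon|D_K|^\varepsilon$, and we apply \eqref{BS}.
\end{proof}

\subsection{Non-vanishing modulo primes}\label{modp}
Here and in \S4 we fix an abelian variety $A$ over $F$, an $F$-morphism $\Phi:X_U\to A$, and an invariant differential $\theta$ on $A$ over $F$ such that $\Phi^*\theta\ne0$. We take $L=F$ and
$$f=\Phi^*\theta.$$
We enlarge $S$ so that, outside $S$, the variety $A$ extends to an abelian scheme $\CA$ on which $\theta$ is regular. A prime $\fp$ is \emph{admissible} for $K$ if $\fp\notin S$ and $\fp$ is unramified in $K$.

Let $\fp\notin S$ and $t\in\wh K^{(\fp),\times}$. By the N\'eron mapping property, $\Phi\circ T_t$ extends to a morphism from a smooth model of $\fp$-good level to $\CA$. So $T_t^*f$ is regular on that model. For a place $w|\fp$ of $\ov\BQ$, we can therefore reduce $b(t)$ to a cotangent vector $\ov b_w(t)$ of the special fibre at the reduction of $P$.

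\begin{defn}
For admissible $\fp$, let $\rho(\fp)$ be the maximum over $w|\fp$ of the rank of the matrix $(\ov b_w(st))$, where $s,t\in\wh K^{(\fp),\times}$.
\end{defn}

Clearly $\rho(\fp)\le\rho$. The next inequality says that the loss of rank is small for all but a few primes.

\begin{prop}\label{product}
There is a constant $c_0$, independent of $K$, such that
$$\sum_{\fp\ \mathrm{admissible}}\Big(1-\frac{\rho(\fp)}{\rho}\Big)\log\Nm\fp\ \le\ n\Big(h(P)+\frac12\log\rho+c_0\Big).$$
\end{prop}

\begin{proof}
Choose $s_1,\dots,s_\rho$ and $t_1,\dots,t_\rho$ in $\wh K^\times$ such that
$$\Delta=\det\big(a(s_it_j)\big)\ne0.$$
By Lemma \ref{first}, the entries lie in $H$. Below, $w$ runs over the places of a finite extension of $H$ over which $e$ is defined.

The formula for $\xi$ defines an endomorphism of $\wh K^\times$. For $t\in\wh K^\times$ and finite $w$, let $|\xi(t)|_w$ be the absolute value of the component of $\xi(t)$ below $w$. For infinite $w$ put $|\xi(t)|_w=1$. Since $K$ is a CM field, this agrees with the usual meaning when $t\in K^\times$. Since $\xi(t)$ has relative norm one, we have $\sum_wd_w\log|\xi(t)|_w=0$. Define
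$$\Delta_w=|\Delta|_w\,\|e\|_w^{\rho}\,\prod_{i=1}^\rho|\xi(s_it_i)|_w^{-1}.$$
The product formula gives
\begin{equation}\label{pf}
\sum_wd_w\log\Delta_w=-\rho\,h(P).
\end{equation}
By \eqref{equiv}, $\Delta_w$ is unchanged when any $s_i$ or $t_j$ is multiplied by an element of $K^\times U_K$. So we may normalise these id\`eles separately at each place.

Let $v$ be the place of $F$ below $w$, and let $C_v\ge1$ be a bound for $\|f(x)\|_w$ as in (M3). For finite $v\notin S$ we can take $C_v=1$.

If $v$ is infinite, then $\|b(t)\|_w=\|f(Pt)\|_w\le C_v$ for all $t$. Hadamard's inequality gives
$$\Delta_w\le(\rho^{1/2}C_v)^\rho.$$

If $v$ is finite, we arrange that all the $s_i$ and $t_j$ are units above $v$. Their $v$-components then lie in $R_v^\times$, and $|\xi(s_it_i)|_w=1$. By (M3) we have $\|b(s_it_j)\|_w\le C_v$, so
$$\Delta_w\le C_v^\rho.$$

If $v=\fp$ is admissible, we arrange further that the $s_i$ and $t_j$ lie in $\wh K^{(\fp),\times}$. Let $\varpi\in F$ be a uniformiser at $\fp$. By (CM2), the image of $P$ at any $\fp$-good level is rational over an extension of $F$ unramified at $\fp$. By \eqref{equiv}, $e$ is a $K^\times$-multiple of some $b(t)$ with $t\in\wh K^{(\fp),\times}$. It follows that $\|e\|_w=|\varpi|_w^l$ for an integer $l$. The matrix $(\varpi^la(s_it_j))$ has entries in the valuation ring of $H$ at $w$, and $\varpi$ is a uniformiser of this ring. Its reduction has rank at most $\rho(\fp)$, and its determinant has absolute value $\Delta_w$. The Smith normal form now gives
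$$\Delta_w\le|\varpi|_w^{\,\rho-\rho(\fp)}.$$

We insert these three bounds in \eqref{pf} and use \eqref{unif}. With $c_0=\sum_vd_v\log C_v$, the sum being over the places of $F$, the result is
$$-\rho\,h(P)\ \le\ \rho\,c_0+\frac\rho2\log\rho-\frac1n\sum_{\fp\ \mathrm{admissible}}\big(\rho-\rho(\fp)\big)\log\Nm\fp.$$
This is the stated inequality.
\end{proof}

\section{Non-vanishing of Heegner points}

We now show that the rank $\rho(\fp)$ is realised by Heegner points of conductor $\fp$. The notation is that of \S\ref{modp}.

\subsection{Setup and main result}\label{hsetup}
Let $\fp$ be admissible, of residue characteristic $p$. Since $R_\fp$ is a maximal order containing $\CO_{K,\fp}$, we can identify it with $\End_{\CO_{F,\fp}}(\CO_{K,\fp})$. Choose $g\in\BB_\fp^\times$ which maps $\CO_{K,\fp}$ onto the sublattice $\CO_{F,\fp}+\fp\CO_{K,\fp}$ of index $\Nm\fp$. Then $g$ is as in (M2), and
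$$K_\fp\cap gR_\fp g^{-1}=\CO_{F,\fp}+\fp\CO_{K,\fp}.$$
Put $Q=Pg$. By (CM2), its image in $X_U$ generates an abelian extension $H(\fp)$ of $K$, whose Galois group we denote by $G_\fp$. As $\CO_K^\times=\CO_F^\times$, there is an exact sequence
$$1\to I_\fp\to G_\fp\to G\to1,\qquad I_\fp=(\CO_K/\fp\CO_K)^\times/(\CO_F/\fp)^\times.$$
The group $I_\fp$ is the inertia group of each prime of $K$ above $\fp$. It is cyclic of order $\Nm\fp-\eta_K(\fp)$, which is at least $2$ and prime to $p$.

\begin{defn}
Let $y=\Phi(Q)\in A(H(\fp))$. For a character $\chi$ of $G_\fp$, the associated Heegner point is
$$y_\chi=\sum_{\gamma\in G_\fp}y^\gamma\otimes\chi(\gamma)\in A(H(\fp))\otimes_\BZ\BC.$$
For a faithful character $\psi$ of $I_\fp$, let $\nu(\fp)$ be the number of $\chi$ with $\chi|_{I_\fp}=\psi$ and $y_\chi\ne0$.
\end{defn}

The rational representation $\BQ[G_\fp]y$ is cyclic, hence multiplicity free. Its set of characters is stable under Galois conjugation, and in particular under inversion. So this set equals $\{\chi\ |\ y_\chi\ne0\}$. The faithful characters of $I_\fp$ are all conjugate, so $\nu(\fp)$ does not depend on $\psi$.

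\begin{thm}\label{congruence}
For every admissible prime $\fp$, we have $\nu(\fp)\ge\rho(\fp)-2\dim A$.
\end{thm}

Together with Proposition \ref{product}, this immediately gives the following.

\begin{cor}\label{heegner}
Let $0<\delta<1$. We have
$$\nu(\fp)\ge(1-\delta)\rho-2\dim A$$
for all admissible primes $\fp$ outside a set satisfying
$$\sum\log\Nm\fp\ \le\ \frac n\delta\Big(h(P)+\frac12\log\rho+c_0\Big).$$
\end{cor}

\subsection{Secants}\label{secants}
Let $w|\fp$ be a place of $\ov\BQ$, giving an embedding $\ov\BQ\subset\ov F_\fp$. Let $\CO$ be the valuation ring of $\ov F_\fp$, with maximal ideal $\fm$ and residue field $k$.

Let $Y$ be a smooth curve over $\CO$, and let $Q_0,Q_1\in Y(\CO)$ be distinct points with the same reduction $\ov Q$. There is a smallest ideal modulo which they agree. It has the form $d\CO$ with $0\ne d\in\fm$, since it is generated by the difference of the values of an \'etale coordinate. The rule
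$$\phi\longmapsto\frac{\phi(Q_1)-\phi(Q_0)}{d}\ \bmod\fm$$
is a non-zero derivation on the local ring of $Y$ at $\ov Q$. It defines a non-zero tangent vector $\partial$ to the special fibre at $\ov Q$. Both $d\CO$ and $\partial$ are compatible with \'etale maps, because an \'etale coordinate pulls back to an \'etale coordinate.

\begin{lem}\label{secant}
Let $\CA_d$ be the kernel of $\CA(\CO)\to\CA(\CO/d\CO)$. There is a homomorphism $\ell:\CA_d\to k$, depending only on $d$ and $\theta$, with the following property. For $Y,Q_0,Q_1$ as above and any $\CO$-morphism $\Psi:Y\to\CA$, the point $\Psi(Q_1)-\Psi(Q_0)$ lies in $\CA_d$, and
$$\ell\big(\Psi(Q_1)-\Psi(Q_0)\big)=\big\langle(\Psi^*\theta)(\ov Q),\partial\big\rangle.$$
\end{lem}

\begin{proof}
The ideal $d\CO/d\fm$ of $\CO/d\fm$ has square zero, and division by $d$ identifies it with $k$. So the kernel of $\CA(\CO/d\fm)\to\CA(\CO/d\CO)$ is identified, as a group, with the Lie algebra of $\CA_k$. Explicitly, a point $x$ corresponds to the derivation $\phi\mapsto(\phi(x)-\phi(0))/d \bmod \fm$. Let $\ell(x)$ be the value of $\theta$ on this derivation.

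Since $\theta$ is invariant under translation, we may replace $\Psi$ by $\Psi-\Psi(Q_0)$. The derivation attached to $\Psi(Q_1)$ is then $\Psi_*\partial$, and the formula follows.
\end{proof}

\subsection{Non-vanishing}

\begin{proof}[Proof of Theorem \ref{congruence}]
Choose $w|\fp$ at which the rank $\rho(\fp)$ is attained. Choose an element $\iota$ of the inertia group of $w$ in $\Gal(\ov\BQ/K)$ whose image in $I_\fp$ is non-trivial. Put
$$z=y^\iota-y,\qquad\Lambda=\BZ[G_\fp]z\subset A(H(\fp)).$$

\emph{The leading term.} At every $\fp$-good level contained in $U$, the points $Q_0=Q$ and $Q_1=Q^\iota$ are distinct by (CM2). They have the same reduction $\ov Q$ because $\iota$ lies in inertia. By (M1) and \S\ref{secants}, they determine an element $d$ and a non-zero tangent vector $\partial$ at $\ov Q$, independently of the level.

Let $t\in\wh K^{(\fp),\times}$. It commutes with $g$, so $Q^{\sigma_t}=Ptg=Qt$. As $\Phi$ and $T_t$ are defined over $F$, we get
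$$z^{\sigma_t}=\Phi(Q^\iota t)-\Phi(Qt).$$
Lemma \ref{secant}, applied to $\Psi=\Phi\circ T_t$, shows that $z^{\sigma_t}\in\CA_d$ and
\begin{equation}\label{leading}
\ell(z^{\sigma_t})=\big\langle(T_t^*f)(\ov Q),\partial\big\rangle.
\end{equation}
By weak approximation, $\wh K^{(\fp),\times}$ surjects onto $G_\fp$. Hence $\Lambda\subset\CA_d$, and we can define $\beta:G_\fp\to k$ by $\beta(\gamma)=\ell(z^\gamma)$.

\emph{Comparison with $P$.} Take $\sigma$ and $u$ as in (M2), so that $\ov Q$ is the reduction of $P^\sigma u$. The map $T_u^*$ identifies the cotangent line at $\ov Q$ with the cotangent line at the reduction of $P^\sigma$. It sends $(T_t^*f)(\ov Q)$ to the reduction of
$$(T_{ut}^*f)(P^\sigma)=b(ut)^\sigma,$$
where we have used that $T_{ut}^*f$ is defined over $F$. Since $\sigma$ preserves $w$, formula \eqref{leading} becomes
\begin{equation}\label{compare}
\beta(\sigma_t)=J\big(\ov b_w(ut)\big)\qquad(t\in\wh K^{(\fp),\times}).
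\end{equation}
Here $J$ is a bijection from the cotangent line at the reduction of $P$ onto $k$. It is independent of $t$, and semilinear for the automorphism of $k$ induced by $\sigma$.

Two properties of $\beta$ follow. First, the matrix $(\beta(\gamma\gamma'))_{\gamma,\gamma'\in G_\fp}$ has rank $\rho(\fp)$.

Second, let $\alpha\in K^\times$ be a unit above $\fp$, and put $\alpha'=\alpha\alpha_\fp^{-1}\in\wh K^{(\fp),\times}$. The image of $\alpha'$ in $G_\fp$ is the class of $\alpha^{-1}$ in $I_\fp$. Since $\alpha_\fp\in U_K$, equation \eqref{equiv} gives $b(\alpha't)=\xi(\alpha)b(t)$. So \eqref{compare} yields
\begin{equation}\label{type}
\beta(i\gamma)=\ov\psi(i)\,\beta(\gamma)\qquad(i\in I_\fp,\ \gamma\in G_\fp),
\end{equation}
where $\ov\psi(\alpha^{-1})$ is the reduction of $\xi(\alpha)^\sigma$ modulo $w$. The character $\ov\psi:I_\fp\to k^\times$ is faithful. Indeed, suppose that $\xi(\alpha)\equiv1$ modulo $w$. Then $\alpha\equiv\ov\alpha$ modulo one prime of $K$ above $\fp$, and by conjugation modulo $\fp\CO_K$. Since $\fp$ is unramified, the class of $\alpha$ lies in $(\CO_F/\fp)^\times$.

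\emph{Counting characters.} Let $W$ be the ring of Witt vectors of $k$, and let $\psi:I_\fp\to W^\times$ be the Teichm\"uller lift of $\ov\psi$. As $p\nmid|I_\fp|$, the module $\Lambda\otimes_\BZ W$ is the direct sum of its $I_\fp$-eigenspaces. Let $\Lambda_\psi$ be the $\psi$-eigenspace.

For $\gamma\in G_\fp$, the homomorphism $x\mapsto\ell(x^\gamma)$ extends to a $W$-linear map $\Lambda\otimes W\to k$. By \eqref{type}, these maps factor through $\Lambda_\psi/p\Lambda_\psi$. By the first property of $\beta$, they span a $k$-vector space of dimension $\rho(\fp)$. Thus
$$\dim_k\Lambda_\psi/p\Lambda_\psi\ge\rho(\fp).$$
The torsion subgroup of $\Lambda$ is a finite subgroup of $A(\ov\BQ)$, so it is generated by $2\dim A$ elements. Therefore
$$\rank_W\Lambda_\psi\ge\rho(\fp)-2\dim A.$$
Finally, $\Lambda\otimes\BQ$ is contained in the multiplicity free representation $\BQ[G_\fp]y$, and $\psi$ is faithful. So $\rank_W\Lambda_\psi\le\nu(\fp)$.
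\end{proof}

\begin{remark}
Theorem \ref{congruence} holds for every admissible prime. The exceptional set in Theorem \ref{main1} comes, apart from the inadmissible primes, only from Proposition \ref{product}. For a fixed prime $\fp$, a bound $\rho(\fp)\gg_\varepsilon|D_K|^{1/2-\varepsilon}$ would give the bound of Conjecture \ref{conj} at the fixed conductor $\fc\fp$. We do not know how to prove such a bound.
\end{remark}

\section{Main results}

It remains to choose the curve and the test vector, and to pass from periods to L-functions.

\subsection{Torus embeddings and test vectors}\label{local}
For $\chi$ satisfying (C1), let $\Sigma(\pi,\chi)$ be the set of places $v$ of $F$ with
$$\epsilon(1/2,\pi_v,\chi_v)\ne\chi_v(-1)\,\eta_{K,v}(-1).$$
We have $\epsilon(\pi,\chi)=(-1)^{|\Sigma(\pi,\chi)|}$. A prime in $\Sigma(\pi,\chi)$ divides $\fn$ and does not split in $K$. We use the following three results; see \cite[Ch.~1]{YZZ} for this formulation.
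\begin{itemize}
\item[(TS)] (Tunnell \cite{Tu}, Saito \cite{Sa}.) Exactly one quaternion algebra over $F_v$ contains $K_v$ and carries a Jacquet--Langlands transfer $\pi_v'$ of $\pi_v$ with $\mathrm{Hom}_{K_v^\times}(\pi_v'\otimes\chi_v,\BC)\ne0$. It is ramified if and only if $v\in\Sigma(\pi,\chi)$.
\item[(W)] (Waldspurger \cite{Wa}.) If a form in the transfer of $\pi$ to a quaternion algebra over $F$ has a non-zero toric period against $\chi$, then $L(1/2,\pi,\chi)\ne0$.
\item[(GZ)] (Yuan--Zhang--Zhang \cite{YZZ}.) Suppose that $\pi$ has a transfer $\pi^\BB$ to $\BB^\times$. There exist a simple abelian variety $A$ over $F$ and an embedding of the field $M=\End^0(A)$ into $\BC$ such that
$$\pi_A=\varinjlim_V\mathrm{Hom}^0(\mathrm{Jac}(X_V),A)$$
satisfies $\pi_A\otimes_M\BC\simeq\pi^\BB_f$. By means of the Hodge class, a multiple of any element of $\pi_A$ is a morphism $X_V\to A$. Let $\chi$ have finite order and let $\Phi\in\pi_A$. If the average of $\Phi(Pt)\otimes\chi(t)$ over $t$ is non-zero in $A(K^\ab)_\BQ\otimes_M\BC$, then $\chi$ satisfies (C1) and $L(s,\pi,\chi)$ has a simple zero at $s=1/2$.
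\end{itemize}

Let $\chi_0$ be a character over $K$ with the root number required in Theorem \ref{main1} or Theorem \ref{main0}. In the first case, $\Sigma(\pi,\chi_0)$ has odd cardinality and contains all the infinite places. In the second, it has even cardinality and contains all the infinite places except $\tau$. In both cases, let $\BB$ be the totally definite incoherent algebra ramified at $\Sigma(\pi,\chi_0)\cup\{\tau\}$.

Let $S_0$ be the set of primes dividing $2\fn\fc$, and put
$$K_{S_0}=\prod_{v\in S_0}K_v,\qquad Z=\prod_{v\in S_0}\CO_{K,v}^\times.$$
As $K$ and $\chi_0$ vary, the triples $(\BB,K_{S_0},\chi_0|_Z)$ fall into finitely many isomorphism classes, because $\chi_0$ has conductor $\fc\CO_K$. It is enough to treat one class at a time, so we fix one.

We fix an embedding $K_{S_0}\hookrightarrow\BB_{S_0}$ and a maximal order $R$ containing the integers of $K_{S_0}$. For $v\notin S_0$ we have $R_v\simeq\End_{\CO_{F,v}}(\CO_{K,v})$. So for each $K$ in the class with $\CO_K^\times=\CO_F^\times$, the fixed embedding extends to a marking. By (TS) and the compactness of $Z$, we have the following.
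\begin{itemize}
\item[(TV)] There is a non-zero vector in $\pi^\BB_f$ which is fixed by $R_v^\times$ for all $v\notin S_0$, and on which $Z$ acts by $\chi_0^{-1}$.
\end{itemize}
This condition involves only the fixed class. The choices below are therefore independent of $K$.

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $A$ and $M$ be as in (GZ). By (TV), there is a non-zero $\Phi\in\pi_A$, fixed by $R_v^\times$ for $v\notin S_0$, such that every character of $Z$ occurring in $\BQ[Z]\Phi$ is a Galois conjugate of $\chi_0|_Z$. After scaling, $\Phi$ is a non-constant morphism $X_U\to A$, with $U_v=R_v^\times$ for $v\notin S_0$. Choose $\theta$ with $\Phi^*\theta\neq0$, and choose $S\supset S_0$ as in \S\ref{modp}.

Let $\CE_K$ consist of the inadmissible primes and the exceptional primes of Corollary \ref{heegner} for $\delta=1/2$. We have $\log\rho\le\log|G|\ll\log|D_K|$, and the inadmissible primes contribute $O(\log|D_K|)$ to $\sum\log\Nm\fp$. So part (2) follows from Proposition \ref{height}.

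Let $\fp\notin\CE_K$ and let $|D_K|$ be large. Proposition \ref{kummer} gives
$$\nu(\fp)\ge\rho/2-2\dim A\gg4^{-r_K}h_K.$$
There are $\varphi(\Nm\fp-\eta_K(\fp))\,\nu(\fp)$ characters $\chi$ of $G_\fp$ which are faithful on $I_\fp$ and satisfy $y_\chi\ne0$.

We check that each of them has conductor $\fc\fp\CO_K$. It is unramified outside $S_0\cup\{\fp\}$. At each prime above $\fp$ it is ramified, and its restriction to the units factors through the residue field. For $t\in Z$ we have $y^{\sigma_t}=\Phi(Qt)$, so $\BQ[Z]y$ is a quotient of $\BQ[Z]\Phi$. Hence $\chi|_Z$ is a Galois conjugate of $\chi_0|_Z$, and has the same conductor.

Now decompose $A(H(\fp))\otimes_\BZ\BC$ according to the embeddings $j:M\to\BC$. Consider the pairs $(j,\chi)$ for which $\chi$ is faithful on $I_\fp$ and the $j$-component of $y_\chi$ is non-zero. This set is stable under $\mathrm{Aut}(\BC)$, which is transitive on the embeddings. So the embedding that gives $\pi$ occurs in at least
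$$\varphi(\Nm\fp-\eta_K(\fp))\,\nu(\fp)\big/[M:\BQ]$$
pairs. For the characters in these pairs, apply (GZ) to the vector $\Phi\circ T_g\in\pi_A$, with $g$ as in \S\ref{hsetup}. It shows that $\chi\in\fX_{K,\fc\fp}$ and that $L(s,\pi,\chi)$ has a simple central zero. This proves the first inequality of part (1). The second follows from Proposition \ref{kummer} and $\varphi(m)\gg_\varepsilon m^{1-\varepsilon}$.

For the final assertion, the prime ideal theorem gives $\sum_{\Nm\fp\le x}\log\Nm\fp\sim x$. By part (2), some prime of norm $O_\varepsilon(|D_K|^\varepsilon)$ lies outside $\CE_K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{elliptic}]
For (1), take $\fc=1$, $\chi_0=1$, and let $\pi$ be attached to $E$. In the preceding proof $A$ is isogenous to $E$. Each character produced there factors through $\Gal(K[p]/K)$ and has $y_\chi\ne0$. So the rank of $E(K[p])$ is at least the number of these characters.

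For (2), let $N$ be the conductor of $E$, let $X_U=X_0(N)$, and let $\Phi:X_0(N)\to E$ be a modular parametrisation. Since the primes dividing $N$ split in $K$, there is a marking with $U_K=\wh\CO_K^\times$. Then $G=\Cl_K$ and $H(p)=K[p]$. The class number is odd by genus theory, so Proposition \ref{kummer} gives $\rho=h_K$. Apply Corollary \ref{heegner} with $\delta/2$ in place of $\delta$, together with Proposition \ref{height}. Once $h_K\ge4/\delta$, we obtain $\nu(p)\ge(1-\delta)h_K$ outside a set of primes of the stated size. Each of the $\varphi(p-\eta_K(p))$ faithful characters of $I_p$ has $h_K$ extensions to $G_p$. The bound on the rank follows, and (GZ) gives the statement on simple zeros.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main0}]
The holomorphic differentials on $X\otimes_F\BC$ are the cusp forms on $B^\times$ which are holomorphic of weight two at $\tau$ and invariant at the other infinite places. Those in the transfer of $\pi$ form a copy of $\pi_f^\BB$, which is defined over $\ov\BQ$. So we may take the vector in (TV) to be a differential $f$ on some $X_U\otimes_FL$, where $L$ is a number field and $U_v=R_v^\times$ for $v\notin S_0$. By Proposition \ref{kummer}, there are $\gg4^{-r_K}h_K$ characters $\Xi$ with $c(\Xi)\ne0$.

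For such a $\Xi$, the formula $\chi(x)=\xi(x_\tau)\,\Xi(x_f)^{-1}$ defines a Hecke character over $K$, unramified outside $S_0$. The non-vanishing of $c(\Xi)$ forces $\Xi$ to agree with $\omega$ on $\wh F^\times$ and with $\chi_0^{-1}$ on $Z$. Hence $\chi$ satisfies (C1) and (C2). Up to a non-zero factor, $c(\Xi)$ is the toric period against $\chi$ of a translate of the automorphic form $f$. So $L(1/2,\pi,\chi)\ne0$ by (W).

If $\xi$ gives the infinity type opposite to the prescribed one, we compose each $\chi$ with complex conjugation on $K$. This preserves (C1), (C2) and the L-function.
\end{proof}

\end{document}
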